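\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Correctors and Discontinuous Minimizers]{Correctors and Discontinuous Minimizers for the $p$-Laplace System with Rough Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$p$-Laplace system, measurable coefficients, De Giorgi's theorem, correctors, layered media, coated ellipsoids}
\subjclass[2020]{Primary 35B65; Secondary 35J47, 35J92, 35B27}

\begin{abstract}
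We show that De Giorgi's continuity theorem fails for the $p$-Laplace system with a measurable scalar coefficient bounded above and below. For every $p\in(1,2)\cup(4,\infty)$ there is, in sufficiently high dimension, a bounded discontinuous minimizer with two components. For $p<4/3$,ature dimension three suffices. The minimizer is built from exact correctors for layered and dispersed microstructures, chosen so that the local field is very small on thin layers.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the continuity of vector valued potentials in a heterogeneous power-law material. The material is specified by an exponent $1<p<\infty$ and a measurable scalar function $a$ with $1\le a\le\Lambda$. Its energy is
\begin{equation}\label{energy}
\int a(x)|\nabla u|^p\,dx,\qquad u:\R^n\to\R^N,
\end{equation}
and the local minimizers are the weak solutions of
\begin{equation}\label{system}
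-\dv\big(a(x)|\nabla u|^{p-2}\nabla u\big)=0 .
\end{equation}
No regularity is imposed on $a$.

For $N=1$, solutions are H\"older continuous by De Giorgi's theorem \cite{DG57} and its nonlinear extension \cite{GG}. The same holds for every $N$ when $p=2$, since the system decouples. For general elliptic systems in dimension $n\ge3$ continuity fails \cite{DG68,SY}. The system \eqref{system} is the basic model of the class that usually behaves like a single equation, because its energy depends on $\nabla u$ only through $|\nabla u|$. It is therefore a natural question whether De Giorgi's theorem holds for \eqref{system}. To our knowledge this question has remained open.

We answer it in the negative. For each $p\in(1,2)\cup(4,\infty)$ we construct, in a suitable dimension and with $N=2$, a bounded minimizer that is discontinuous at the origin; see Theorem~\ref{main}. For $1<p<4/3$ the example is three dimensional. Our method does not decide the range $2<p\le4$.

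The approach comes from the work of Jimenez and Lipton \cite{JL}, which develops the corrector theory of \cite{DMD} for layered and dispersed power-law composites. There the local field is approximated by a corrector applied to a piecewise constant approximation of the macroscopic gradient, and its excursions are read off from the corrector. We use this idea in the opposite direction and design the microstructure to produce a prescribed excursion. On layers where the local field is very small, the conductivity $a|\nabla u|^{p-2}$ is very large if $p<2$ and very small if $p>2$. A composite can therefore respond with arbitrarily strong anisotropy although $\Lambda$ stays fixed. We find a discontinuous homogenized solution that uses only such responses, and we correct it to an exact solution of \eqref{system}.

The earlier work on \eqref{system} gives positive results. For constant $a$ the gradient is H\"older continuous \cite{Uh,To,AF}. For measurable $a$, solutions are locally bounded \cite{Me}, and a vectorial De Giorgi iteration yielding boundedness and the convex hull property is developed in \cite{BDNS}. Continuity holds for $p>n-\varepsilon$, where $\varepsilon>0$ depends on the data, by higher integrability \cite{GG}. We refer to \cite{Min} for a survey. The possible loss of strong monotonicity under homogenization is discussed, for scalar equations, in \cite{CG,KS}.

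Several of our tools are classical. The passage from laminates to exact solutions is a form of convex integration \cite{MS}. Staircases of laminates were used to produce singular fields in linear conductors in \cite{Fa,AFS}. The coated ellipsoids are those of Tartar and Milton \cite{Ta,Mi}. The homogenized solution is nonconstant along a snowflake curve of critical points, as in Whitney's example \cite{Wh}. The change of variables behind it is related to the embeddings of Grushin planes in \cite{RV}, and in high dimension we obtain it from a version of Klee's trick \cite{Kl}.

Section~2 contains the definitions and the main results. In Section~3 we compute two families of layered materials, and in Section~4 we construct the homogenized solution. Section~5 provides the exact correctors. The proofs are completed in Section~6.

\section{Statement of the Problem and Main Results}

\subsection{Notation}

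Throughout, $n\ge3$ and $u$ takes values in $\R^2\cong\mathbb C$. The rows of the $2\times n$ matrix $\nabla u$ are the gradients of the components, and the divergence acts on rows. Matrices carry the Euclidean norm. We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. We abbreviate $v\otimes v$ by $v^{\otimes2}$.

A \emph{state} is a pair $(E,A)$, where $E\in\R^{2\times n}$ has rank two and $A$ is a symmetric positive definite $n\times n$ matrix. We regard $E$ as a field, $A$ as a conductivity and $EA$ as a flux. A pair $(u,A)$ is a \emph{solution} in an open set $U$ if $u\in W^{1,1}_{loc}(U)$, $(\nabla u,A)$ is a state almost everywhere, and the flux $\nabla u\,A$ is locally integrable and divergence free.

A solution is \emph{piecewise smooth} if $U$ is covered, up to a null set, by disjoint open sets on which $u$ and $A$ are smooth. It is \emph{piecewise constant} if moreover $(\nabla u,A)$ is constant on each of them. Its \emph{states} are the values of $(\nabla u,A)$ on these sets.

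Let $U$ be bounded. A solution $(\tilde u,\tilde A)$ is a \emph{modification} of $(u,A)$ in $U$ if, after extension by zero, $\tilde u-u$ is Lipschitz on $\R^n$ and $\nabla\tilde u\,\tilde A-\nabla u\,A$ is bounded and divergence free on $\R^n$. We use two elementary facts.

\begin{enumerate}
\item[(M1)] Modifications in countably many disjoint open subsets of $U$ combine to a modification in $U$, provided the changes of gradient and flux are uniformly bounded.
\item[(M2)] Suppose a constant state has a modification in one bounded open set with null boundary. Then it has one in every bounded open $U$, with the same states and with $\sup|\tilde u-u|$ as small as we please. This follows by scaling, Vitali's covering theorem and (M1).
\end{enumerate}

\subsection{Discontinuous Minimizers}

\begin{theorem}\label{main}
Let $p\in(1,2)\cup(4,\infty)$. There is an integer $n(p)$ such that for every $n\ge n(p)$ there exist $\Lambda<\infty$, a measurable $a:\R^n\to[1,\Lambda]$, and a local minimizer
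\[
u\in W^{1,p}_{loc}(\R^n;\R^2)\cap L^\infty(\R^n;\R^2)
\]
of \eqref{energy} whose essential oscillation is at least $1$ on every ball centered at the origin. If $1<p<4/3$ one can take $n(p)=3$. For $n=n(p)$ we have $|\nabla u(x)|\le C/|x|$.
\end{theorem}

In particular the Liouville theorem for bounded entire solutions fails as well. Adding zero components gives examples for all $N\ge2$.

\begin{corollary}\label{smooth}
For these $p,n,\Lambda$ there are smooth coefficients $1\le a_j\le\Lambda$ and corresponding minimizers $u_j$ in $B_1$ which are uniformly bounded but not equicontinuous in $B_{1/2}$.
\end{corollary}

Theorem~\ref{main} is a consequence of the two results that follow.

\subsubsection{Statement of the Corrector Theorem}

For $\det F>0$ and $S$ symmetric positive definite, define the state
\[
[E,F,S]=\Big(EF^{-1},\ \frac{FSF^T}{\det F}\Big).
\]
Thus $F^{-1}$ is the corrector matrix, and $S$ is the conductivity in harmonic coordinates. We say that $[E,F,S]$ \emph{splits} into $[E,F_+,S_+]$ and $[E,F_-,S_-]$ if, for some $\mu\in(0,1)$ and some vectors $\xi$ and $e\neq0$,
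\begin{equation}\label{split}
\begin{gathered}
(F,S)=\mu(F_+,S_+)+(1-\mu)(F_-,S_-),\\
F_+-F_-=\xi\otimes e,\qquad (S_+-S_-)e=0 .
\end{gathered}
\end{equation}
These are the transmission conditions of a layered material. For $M\ge1$ and $t>0$, let $\cG(M,t)$ be the open set of states with
\[
|E|<Mt,\qquad M^{-1}|E|^{p-2}I<A<M|E|^{p-2}I .
\]
Put $\cL_0=\cG(M,t)$. Let $\cL_{j+1}$ consist of $\cL_j$ and of all states that split into two states of $\cL_j$. Finally, put $\cL(M,t)=\bigcup_j\cL_j$. This set increases with $M$ and $t$.

\begin{theorem}[Corrector Theorem]\label{corrector}
Let $(u,A)$ be a piecewise smooth solution in a bounded open set $U$, with bounded gradient and flux and with states in $\cL(M,t)$. For every $\delta>0$ it has a modification $(\tilde u,\sigma I)$ in $U$, with $\sigma$ scalar, such that $|\tilde u-u|\le\delta$ and, almost everywhere,
\begin{equation}\label{final}
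|\nabla\tilde u|\le Ct,\qquad C^{-1}|\nabla\tilde u|^{p-2}\le\sigma\le C|\nabla\tilde u|^{p-2}.
\end{equation}
The constant $C$ depends only on $n$, $p$ and $M$.
\end{theorem}

The proof is in Section~\ref{proofcorrector}.

\subsubsection{A Discontinuous Homogenized Solution}

\begin{theorem}\label{homog}
Let $p\in(1,2)\cup(4,\infty)$. There are $n>p$, with $n=3$ if $p<4/3$, a number $M$, and a piecewise smooth solution $(u_0,A_0)$ in $\R^n$ with the following properties.
\begin{enumerate}
\item $u_0(x)=g(x/|x|)$, where $g$ is a Lipschitz map of $\Sp^{n-1}$ onto the closed unit disc.
\item $|\nabla u_0\,A_0|\lesssim|x|^{1-p}$.
\item The state at $x$ belongs to $\cL(M,1/|x|)$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sechomog}.

\section{Properties of Layered Materials}

\subsection{Elementary Properties}\label{elem}

Replace $(E,F_\pm,S_\pm,e)$ in \eqref{split} by
\[
\big(EF^{-1},\ F_\pm F^{-1},\ FS_\pm F^T/\det F,\ F^{-T}e\big).
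\]
This changes none of the three states. Hence every splitting of a state $(E,A)$ can be written with $F=I$ and $S=A$. Perturbing $E$, and adding the same small symmetric matrix to $S_+$ and $S_-$, we see by induction that \emph{each $\cL_j$ is open}.

Splittings are preserved by the maps $(E,A)\mapsto(tE,t^{p-2}A)$ and $(E,A)\mapsto(EQ^{-1},QAQ^T)$, where $t>0$ and $Q$ is invertible.

We also record the usual rule for diagonal layers of equal thickness. Let $A$ and $A^\pm$ be diagonal, with entries $a_j$ and $a_j^\pm$. Suppose $a_i$ is the harmonic mean of $a_i^\pm$, and $a_j$ is the arithmetic mean of $a_j^\pm$ for each $j\ne i$. Then $(E,A)$ splits into $(E^\pm,A^\pm)$, where $E^\pm$ is $E$ with its $i$-th column multiplied by $a_i/a_i^\pm$. To check \eqref{split}, take $e=e_i$ and $\mu=a_i/(2a_i^+)$, and let $F_\pm$ be the identity with its $i$-th diagonal entry replaced by $a_i^\pm/a_i$.

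In the next two lemmas we consider states $(E,A)$ with
\begin{equation}\label{form}
A=t^{p-2}QDQ^T,\qquad |Q|+|Q^{-1}|\le M_0,
\end{equation}
where $D$ is diagonal. We denote the columns of $t^{-1}EQ$ by $E_1,\dots,E_n$, and we assume $M_0^{-1}\le|E_1|\le M_0$.

\subsection{Highly Conducting Layers}

\begin{lemma}\label{fibers}
Let $1<p<2$ and $0<\lambda<2-p$. Suppose that
\[
D=\diag(1,1,\kappa,\dots,\kappa),\quad \kappa\ge1,\quad |E_2|\le M_0,\quad |E_j|\le M_0\kappa^{-1/\lambda}\ \ (j\ge3).
\]
Then $(E,A)\in\cL(M,t)$ with $M=M(n,p,\lambda,M_0)$.
\end{lemma}

\begin{proof}
We may assume $t=1$ and $Q=I$. Fix $L>1$ with $L^{2-p}\ge4L^\lambda$. In this proof $(x,y,z)$ stands for $\diag(x,y,z,\dots,z)$. Layering normal to $e_1$ and then normal to $e_2$ gives the splittings
\begin{align*}
(1,1,\kappa)&\to\big(L,\,L^{1-p},\,2\kappa-1\big),\ \ \big((2-L^{-1})^{-1},\,2-L^{1-p},\,1\big),\\
\big(L,L^{1-p},2\kappa-1\big)&\to\big(L^{2-p},\,L^{2-p},\,4\kappa-3\big),\\
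&\qquad\big(2L-L^{2-p},\,(2L^{p-1}-L^{p-2})^{-1},\,1\big).
\end{align*}
In each splitting the second state has a conductivity independent of $\kappa$ and a field of norm $\approx|E|$, with constants depending on $L$.

The remaining state has the field $(E_1/L,E_2/L,E_3,\dots,E_n)$. It is again of the form \eqref{form}, with $t=1/L$. Its parameter is $\kappa'=(4\kappa-3)L^{p-2}$, and its normalized columns are $E_1,E_2,LE_3,\dots,LE_n$. Note that
\[
L^{p-2}\kappa\le\kappa'\le L^{-\lambda}\kappa .
\]

Repeat the two splittings until the parameter first drops below $1$, say after $J$ rounds. Then $L^J\le L\kappa^{1/\lambda}$, so all normalized columns stay bounded by $LM_0$. The first normalized column never changes. Hence each state set aside lies in $\cG(M,1)$, with $M$ independent of $J$. The last parameter lies in $[L^{p-2},1)$, so the last state lies in $\cG(M,1)$ too.
\end{proof}

\subsection{Insulating Layers}

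\begin{lemma}\label{walls}
Let $p>4$. Suppose that
\[
D=\diag(1,\kappa,1,\dots,1),\quad 0<\kappa\le1,\quad |E_j|\le M_0\kappa^{p/(p-4)}\ \ (j\ge2).
\]
Then $(E,A)\in\cL(M,t)$ with $M=M(n,p,M_0)$.
\end{lemma}

\begin{proof}
Again let $t=1$ and $Q=I$. If $\kappa>1/2$ there is nothing to prove, so let $\kappa\le1/2$. Define $L$ by $L^{p-4}=4$, and put $\ell=\sqrt{L^2-1}$. First split $[E,I,D]$, with $e=e_1$ and $\mu=1/2$, into $[E,\,I\pm\ell e_2\otimes e_1,\,D]$. The two signs are treated alike, so we take the plus sign.

Let $v_1=(e_1+\ell e_2)/L$ and $v_2=(-\ell e_1+e_2)/L$. These vectors are orthonormal. Split again, with $e=e_2$, into $[E,F_w,S_w]$ with weight $1-\kappa$ and $[E,F_g,S_g]$ with weight $\kappa$. Here $F_w$ and $F_g$ have first column $Lv_1$ and $j$-th column $e_j$ for $j\ge3$, and
\begin{gather*}
F_we_2=\frac{v_2}{2L(1-\kappa)},\qquad F_ge_2=\frac1\kappa\Big(e_2-\frac{v_2}{2L}\Big),\\
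S_w=\diag\Big(\frac{L^{-p}}{2(1-\kappa)},\ \kappa,\ \frac{L^{2-p}}{2(1-\kappa)},\dots\Big),\\
S_g=\diag\Big(\frac{2-L^{-p}}{2\kappa},\ \kappa,\ \frac{2-L^{2-p}}{2\kappa},\dots\Big).
\end{gather*}
Then \eqref{split} holds, $\det F_w=1/(2(1-\kappa))$ and $\det F_g=1/(2\kappa)$.

The state $[E,F_g,S_g]$ has the conductivity
\[
(2-L^{-p})(Lv_1)^{\otimes2}+2\Big(e_2-\frac{v_2}{2L}\Big)^{\otimes2}+(2-L^{2-p})\sum_{j\ge3}e_j^{\otimes2}.
\]
This matrix is positive definite and independent of $\kappa$. The field of this state sends the basis $Lv_1,\ e_2-v_2/(2L),\ e_3,\dots$ to $E_1,\ \kappa E_2,\ E_3,\dots$. So its norm is $\approx1$ as long as the columns $E_j$ are bounded.

In the basis $v_1,v_2,e_3,\dots,e_n$, the state $[E,F_w,S_w]$ has the conductivity
\[
L^{2-p}\diag(1,\kappa',1,\dots,1),\qquad \kappa'=\frac{L^{p-4}\kappa}{2(1-\kappa)}\in[2\kappa,4\kappa].
\]
It is of the form \eqref{form} with $t=1/L$, and its normalized columns are
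\[
E_1,\quad 2L^2(1-\kappa)E_2,\quad LE_3,\ \dots,\ LE_n .
\]

Repeat on both branches until the parameter exceeds $1/2$. The number $J$ of rounds satisfies $2^J\le1/\kappa$. Since $2L^2=2^{p/(p-4)}$, the normalized columns grow in total by a factor of at most $\kappa^{-p/(p-4)}$, so they stay bounded by $M_0$. The last parameter lies in $(1/2,2]$. Hence the last states, and all states set aside, belong to $\cG(M,1)$ with $M$ independent of $J$.
\end{proof}

\begin{remark}
The factor $L^{p-4}$ in $\kappa'$ is the source of the restriction $p>4$.
\end{remark}

\section{Construction of the Homogenized Solution}\label{sechomog}

Write the points of $\Sp^{n-1}\subset\mathbb C\times\R^{n-2}$ as $(e^{i\tau}\cos s,\ \omega\sin s)$, with $0\le s\le\pi/2$ and $|\omega|=1$. Then $s$ is the distance to the great circle $Z_0=\{s=0\}$.

\subsection{A Change of Variables}

\begin{lemma}\label{chart}
Let $0<\nu<1$. Suppose either that $n=3$ and $\nu<1/2$, or that $n$ is sufficiently large in terms of $\nu$. Then there is a Lipschitz homeomorphism $H$ of $\Sp^{n-1}$ with the following properties. The set $H^{-1}(Z_0)$ is null, $H$ is locally bi-Lipschitz outside this set, $H$ is smooth outside a closed null set, and almost everywhere
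\begin{equation}\label{DH}
|DH(\theta)\xi|\approx s(H(\theta))^\nu|\xi|\qquad\text{for all }\xi\perp\theta .
\end{equation}
\end{lemma}

\begin{proof}
\emph{The case $n=3$.} Carry out von Koch's construction, with four pieces of ratio $4^{\nu-1}\in(1/4,1/2)$, outward on the sides of a square. This gives a Jordan curve $\Gamma\subset\Sp^2$ of area zero and a parametrization $f:Z_0\to\Gamma$ with
\begin{equation}\label{snow}
|f(a)-f(a')|\approx|a-a'|^{1-\nu}.
\end{equation}
In particular $\Gamma$ is a quasicircle. So the Riemann maps of the two hemispheres onto the components of $\Sp^2\setminus\Gamma$ extend quasiconformally to $\Sp^2$ \cite{Ah}, and their boundary values differ from $f$ by quasisymmetric maps of the circle.

By \cite{DE}, a quasisymmetric map of the circle extends to a real analytic diffeomorphism of the disc which is bi-Lipschitz for the hyperbolic metric. Composing with the Riemann maps, we extend $f$ to a homeomorphism $\Theta$ of $\Sp^2$ which is smooth and hyperbolically bi-Lipschitz on each open hemisphere. The circle is removable, so $\Theta$ is quasiconformal and therefore quasisymmetric; see \cite{AIM}.

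Quasisymmetry and \eqref{snow} give $\dist(\Theta(y),\Gamma)\approx s(y)^{1-\nu}$. By Koebe's theorem the hyperbolic densities are comparable to the reciprocal distances to the boundary. Hence $|D\Theta(y)\xi|\approx s(y)^{-\nu}|\xi|$. The map $H=\Theta^{-1}$ satisfies \eqref{DH}. It belongs to $W^{1,2}$ and has bounded gradient, so it is Lipschitz.

\smallskip
\emph{A shear.} For large $n$ we use the following construction twice. Let $Y\subset\R^i$ be a compact null set, let $\gamma>0$, and let $\phi:Y\to\R^j$ satisfy $|\phi(a)-\phi(a')|\lesssim|a-a'|^\gamma$. Let $\rho\approx\dist(\cdot,Y)$ be the regularized distance, which is Lipschitz and is smooth outside $Y$ \cite[Ch.~VI]{St}. For $(x,y)\in\R^i\times\R^j$ put
\[
d=\Big(\frac{\rho(x)^2+|y|^2}{1+\rho(x)^2+|y|^2}\Big)^{1/2}\approx\min\big\{1,\ \dist((x,y),Y\times\{0\})\big\}.
\]
Apply a Whitney partition of unity for the complement of $Y\times\{0\}$ to the values of $\phi$ at nearest points, and cut off at unit distance. This gives a compactly supported continuous map $\hat\phi:\R^{i+j}\to\R^j$, smooth outside $Y\times\{0\}$, with
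\[
|\nabla\hat\phi|\lesssim d^{\gamma-1},\qquad |\hat\phi(x,y)-\phi(a)|\lesssim(|x-a|+|y|)^\gamma\quad(a\in Y).
\]
For a large constant $L$ define
\[
P(x,y)=(x,W),\qquad W=\hat\phi(x,y)+Ld^{\gamma-1}y .
\]
The $y$-derivative of $d^{\gamma-1}y$ is symmetric, with eigenvalues between $\min(1,\gamma)d^{\gamma-1}$ and $\max(1,\gamma)d^{\gamma-1}$. Its $x$-derivative is $O(d^{\gamma-1})$. So for large $L$ the symmetric part of $D_yW$ is at least $d^{\gamma-1}I$, and $|DW|\lesssim d^{\gamma-1}$.

It follows that $y\mapsto W$ is strictly monotone and coercive for each $x$. Thus $P$ is a homeomorphism of $\R^{i+j}$, locally bi-Lipschitz outside $Y\times\{0\}$, with $|P(x,y)|\approx|(x,y)|$ near infinity. On tangent vectors,
\begin{equation}\label{shear1}
|\dot x|+d^{1-\gamma}|\dot W|\approx|\dot x|+|\dot y| .
\end{equation}

We also have
\begin{equation}\label{shear2}
d\approx\min\Big\{1,\ \min_{a\in Y}\big(|x-a|+|W-\phi(a)|^{1/\gamma}\big)\Big\}.
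\end{equation}
Since $P$ is a homeomorphism carrying $Y\times\{0\}$ onto the graph of $\phi$, it suffices to check this for small $d$. Taking $a$ nearest to $x$ shows that the right side is $\lesssim d$. Conversely, let $a\in Y$. If $|x-a|\ge|y|$, then $|x-a|\gtrsim d$. Otherwise $|y|\approx d$, and for large $L$
\[
|W-\phi(a)|\ge Ld^{\gamma-1}|y|-C(2|y|)^\gamma\gtrsim d^\gamma .
\]

\smallskip
\emph{The case of large $n$.} By Assouad's embedding theorem \cite{As}, for all sufficiently large $k$ there is a map $f$ from the unit circle $\Sp^1\subset\R^2$ into a hyperplane of $\R^k$ that satisfies \eqref{snow}. Put $n=k+3$. Let $P_1,d_1$ be the shear and its distance function for
\[
Y=\Sp^1,\qquad \phi=f,\qquad \gamma=1-\nu .
\]
Let $P_2,d_2$ be those for
\[
Y=f(\Sp^1),\qquad \phi=f^{-1},\qquad \gamma=1/(1-\nu).
\]
We regard both as maps into $\R^2\times\R^k$, with coordinates $(z,x)$.

At preimages of the same point, \eqref{shear2} gives $d_2\approx d_1^{1-\nu}$. If a tangent vector $(\dot z,\dot x)$ is the image of $\xi_1$ under $DP_1$ and of $\xi_2$ under $DP_2$, then \eqref{shear1} gives
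\[
|\xi_1|\approx|\dot z|+d_1^\nu|\dot x|,\qquad |\xi_2|\approx|\dot x|+d_1^{-\nu}|\dot z| .
\]
Hence $H=P_1^{-1}\circ P_2$ satisfies $|DH\xi|\approx(d_1\circ H)^\nu|\xi|$.

The map $H$ is continuous, and locally bi-Lipschitz outside the set $f(\Sp^1)\times\{0\}$. This set lies in a plane of codimension two, so $H$ is Lipschitz. It is smooth outside a closed null set. Near infinity $|H(x)|\approx|x|$ and $|DH\xi|\approx|\xi|$. Conjugating by the stereographic projection, which takes $\Sp^1\times\{0\}$ to $Z_0$, proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{homog}}

Choose $\nu$ and $q$ as follows:
\begin{equation}\label{param}
\begin{aligned}
&\text{for }1<p<2:&&\frac{2(p-1)}p<\nu<1,&&q=2;\\
&\text{for }p>4:&&\frac{3p-4}{4p-8}\le\nu<1,&&q=2\nu .
\end{aligned}
\end{equation}
In both cases $1<q\le2$ and $2\nu\le q$. Take $n$ and $H$ as in Lemma~\ref{chart}, with $p<n$ and $\nu(n-1)<n-2$. If $p<4/3$ we can take $\nu<1/2$ and $n=3$. Put $\beta=\nu(n-1-p)$. Then
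\begin{equation}\label{integrable}
\beta+\nu<n-2 .
\end{equation}

\subsubsection{An equation on the sphere}

Choose smooth functions $R,m,w$ on $(0,\pi/2]$ with $R'<0$ and $m,w>0$, such that
\begin{align*}
R&=1-s^q,&m&=s^{-\beta},&w&=s^{2-q}&&\text{near }s=0,\\
R&=\cos s,&m&=1,&w&=1&&\text{near }s=\pi/2 .
\end{align*}
Let $\epsilon_1=\partial_\tau/\cos s$ and $\epsilon_2=\partial_s$, and complete them to an orthonormal tangent frame $\epsilon_1,\dots,\epsilon_{n-1}$. Define
\[
G=R(s)e^{i\tau},\qquad K_0=m\Big(w\,\epsilon_2^{\otimes2}+\sum_{j\ne2}\epsilon_j^{\otimes2}\Big).
\]
Both are smooth outside $Z_0$, and $G$ is Lipschitz and maps onto the closed unit disc.

With $\varpi=\cos s\,\sin^{n-3}s$, we have on $\{s>0\}$
\[
-\dv(\nabla G\,K_0)=\varphi(s)\,G,\qquad \varphi=\frac{m}{\cos^2s}-\frac{(\varpi mwR')'}{\varpi R}.
\]
Near $s=\pi/2$ this gives $\varphi=n-1$. Near $s=0$ we have $mwR'=-qs^{1-\beta}$. Therefore $|\varphi|\lesssim m$ everywhere.

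We may test this equation with any bounded function $\zeta$ that is locally Lipschitz outside $Z_0$ and satisfies $|\nabla\zeta|\lesssim s^{-\nu}$. Indeed, $\{s<\delta\}$ has measure $\approx\delta^{n-2}$, so all integrals converge by \eqref{integrable}. A cutoff depending on $s/\delta$ produces an error of order
\[
\delta^{-1}\,\delta^{1-\beta}\,\delta^{n-2}\longrightarrow0 .
\]

From now on $s$, and all functions of $s$ and $\tau$, are evaluated at $H(\theta)$. Put
\[
g=G\circ H,\qquad J=|\det DH|\approx s^{\nu(n-1)},\qquad K=J\,DH^{-1}K_0\,DH^{-T}.
\]
For smooth $\zeta$, the function $\zeta\circ H^{-1}$ is an admissible test function by \eqref{DH}. Changing variables gives
\begin{equation}\label{sphere}
\int_{\Sp^{n-1}}(\nabla g\,K)\nabla\zeta=\int_{\Sp^{n-1}}J\varphi\,g\,\zeta .
\end{equation}
Note that $mJ\approx s^{\nu p}$. In particular $\nabla g\,K$ and $J\varphi$ are bounded.

\subsubsection{The flux}

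Write $x=r\theta$ with $r=|x|$, and set
\begin{equation}\label{flux}
u_0(x)=g(\theta),\qquad B_0=r^{1-p}\Big(\nabla g\,K+\frac{J\varphi}{n-p}\,g\otimes\theta\Big).
\end{equation}
For $\zeta\in C_0^\infty(\R^n)$, integration by parts in $r$, which uses $n>p$, gives
\[
\int B_0\nabla\zeta\,dx=\int_0^\infty r^{n-p-1}\int_{\Sp^{n-1}}\big((\nabla g\,K)\nabla_\theta\zeta-J\varphi\,g\,\zeta\big)\,d\theta\,dr .
\]
This vanishes by \eqref{sphere}. Thus $\dv B_0=0$ in $\R^n$, and $|B_0|\lesssim r^{1-p}$.

\subsubsection{The conductivity}

Put
\[
t=\frac{s^\nu}{r},\qquad h=(mJs^{-\nu p})^{1/2}\approx1,\qquad X_j=h\,s^\nu DH^{-1}\epsilon_j\quad(j<n).
\]
By \eqref{DH}, the $X_j$ form a uniformly bounded and uniformly nondegenerate basis of $\theta^\perp$. We have
\begin{gather}
K=s^{\nu(p-2)}\Big(wX_2^{\otimes2}+\sum_{j\ne2}X_j^{\otimes2}\Big),\notag\\
\nabla u_0X_1=\frac{thR}{\cos s}\,ie^{i\tau},\qquad \nabla u_0X_2=thR'e^{i\tau},\label{cols}\\
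\nabla u_0X_j=0\quad(3\le j<n),\qquad \nabla u_0\,\theta=0 .\notag
\end{gather}
Here $R/\cos s\approx1$ and $|R'|\approx s^{q-1}$. In particular $\nabla u_0$ has rank two. Define
\[
b=\frac{J\varphi R}{(n-p)\,h\,s^{\nu(p-1)}R'},\qquad c=L_0s^{2\nu-q}.
\]
Then $|b|\lesssim s^{\nu+1-q}$. We fix $L_0$ so large that $c\ge1$ and $b^2\le cw/2$. Let
\[
A_0=t^{p-2}\Big(X_1^{\otimes2}+wX_2^{\otimes2}+b\,(\theta\otimes X_2+X_2\otimes\theta)+c\,\theta^{\otimes2}+c\sum_{3\le j<n}X_j^{\otimes2}\Big).
\]
By \eqref{flux} and \eqref{cols}, $\nabla u_0\,A_0=B_0$. The pair $(u_0,A_0)$ is smooth outside a closed null cone.

Put $X_n=\theta+(b/c)X_2$ and complete the square:
\[
A_0=t^{p-2}\Big(X_1^{\otimes2}+w'X_2^{\otimes2}+c\sum_{j=3}^nX_j^{\otimes2}\Big),\qquad w'=w-\frac{b^2}c\in[w/2,\,w].
\]
Since $|b/c|\lesssim s^{1-\nu}$, the basis $X_1,\dots,X_n$ of $\R^n$ is uniformly bounded and nondegenerate. By \eqref{cols},
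\begin{equation}\label{sizes}
|\nabla u_0X_1|\approx t,\qquad |\nabla u_0X_2|\approx ts^{q-1},\qquad |\nabla u_0X_j|\lesssim ts^{q-\nu}\quad(j\ge3).
\end{equation}
So $A_0$ has the form \eqref{form}, where the columns of $Q$ are the $X_j$ multiplied by factors $\approx1$, and $D$ is as follows.

If $p<2$, then $w'\approx1$ and $D=\diag(1,1,\kappa,\dots,\kappa)$ with $\kappa=c\approx s^{2\nu-2}$. Put $\lambda=(2-2\nu)/(2-\nu)$. Then $s^{q-\nu}\approx\kappa^{-1/\lambda}$. The inequality $\lambda<2-p$ is equivalent to $\nu>2(p-1)/p$. Hence Lemma~\ref{fibers} applies.

If $p>4$, then $c$ is constant and $D=\diag(1,\kappa,1,\dots,1)$ with $\kappa=(2s/\pi)^{2-2\nu}\approx w'$. By \eqref{sizes}, every normalized column except the first is $O(s^{2\nu-1})$. The condition on $\nu$ in \eqref{param} is equivalent to
\[
2\nu-1\ge(2-2\nu)\,\frac{p}{p-4}.
\]
Hence Lemma~\ref{walls} applies.

In both cases the state at $x$ lies in $\cL(M,t)$ with $M$ independent of $x$. Since $t\le2/r$, doubling $M$ completes the proof. \qed

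\section{Some Lemmas on Exact Correctors}

The first lemma makes a solution piecewise constant while keeping the conductivity symmetric.

\begin{lemma}\label{affine}
Let $(u,A)$ be a piecewise smooth solution in a bounded open set $U$, with states in an open set $\mathcal O$, and let $\delta>0$. Then it has a piecewise constant modification with states in $\mathcal O$, which changes the function, the gradient and the flux by at most $\delta$.
\end{lemma}

\begin{proof}
We first represent the flux by potentials near a point of smoothness. Since $\nabla u$ has rank two, we can choose linear functions $z_3,\dots,z_n$ such that $z=(u^1,u^2,z_3,\dots,z_n)$ maps a neighborhood of the point diffeomorphically onto a box.

For $\alpha=1,2$, let $\omega_\alpha$ be the closed $(n-1)$-form defined by $d\zeta\wedge\omega_\alpha=(A\nabla u^\alpha\cdot\nabla\zeta)\,dx$. Write
\[
dz_i\wedge\omega_\alpha=m_{\alpha i}\,dz_1\wedge\dots\wedge dz_n .
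\]
With derivatives taken in $z$, we have $\sum_i\partial_im_{\alpha i}=0$. Also $m_{12}=m_{21}$, because $A$ is symmetric. Hence there are smooth functions $N_{\alpha i}$, $i<n$, with
\[
\partial_nN_{\alpha i}=m_{\alpha i},\qquad \sum_{i<n}\partial_iN_{\alpha i}=-m_{\alpha n},\qquad N_{12}=N_{21}.
\]
To find them, solve the second equation on one slice $z_n=\mathrm{const}$ using only $N_{11}$ and $N_{22}$, and then integrate the first equation in $z_n$. Wedging with each $dz_j$ shows that
\begin{equation}\label{potential}
\omega_\alpha=(-1)^n\sum_{i<n}dz_1\wedge\dots\wedge dz_{i-1}\wedge dN_{\alpha i}\wedge dz_{i+1}\wedge\dots\wedge dz_{n-1}.
\end{equation}

Cover $U$, up to a null set, by disjoint closed balls, each contained in such a neighborhood. In each ball, interpolate $u$ and the $N_{\alpha i}$ affinely on a locally finite, uniformly nondegenerate triangulation whose mesh is small and tends to zero at the boundary. The interpolants $\tilde u,\tilde N_{\alpha i}$ have the original boundary values and are as close to $u,N_{\alpha i}$ in $W^{1,\infty}$ as we please.

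Define $\tilde\omega_\alpha$ by \eqref{potential}, using $\tilde u,\tilde N_{\alpha i}$ and the same $z_3,\dots,z_n$. Let $\tilde B$ be the corresponding flux. Wedge products of differentials of Lipschitz functions are closed. So $\tilde B-\nabla u\,A$, extended by zero outside the ball, is divergence free. Moreover, for $\alpha,\alpha'\in\{1,2\}$,
\[
d\tilde u^{\alpha'}\wedge\tilde\omega_\alpha=(-1)^{n+1}\,d\tilde N_{\alpha\alpha'}\wedge d\tilde u^1\wedge d\tilde u^2\wedge dz_3\wedge\dots\wedge dz_{n-1}.
\]
Since $\tilde N_{12}=\tilde N_{21}$, the matrix $\tilde B\,\nabla\tilde u^T$ is symmetric.

On a simplex let $E=\nabla\tilde u$, and let $\bar A$ be the value of $A$ at the barycenter. Put $\Delta=\tilde B-E\bar A$ and $E^+=E^T(EE^T)^{-1}$. Then $\Delta$ is small and $\Delta E^T$ is symmetric. Therefore
\[
\tilde A=\bar A+E^+\Delta+(E^+\Delta)^T-E^+\Delta E^T(E^+)^T
\]
is symmetric, is close to $\bar A$, and satisfies $E\tilde A=\tilde B$. The original states on the closed ball form a compact subset of $\mathcal O$. So $(E,\tilde A)\in\mathcal O$ if the mesh is fine enough. We conclude by (M1).
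\end{proof}

The second lemma realizes a layered material inside a thin lens.

\begin{lemma}\label{lens}
Suppose $(E,A)$ splits into two states of an open set $\mathcal O$. Then in every bounded open set the constant state $(E,A)$ has a piecewise smooth modification with states in $\mathcal O$ and with $\sup|\tilde u-u|$ arbitrarily small.
\end{lemma}

\begin{proof}
By Section~\ref{elem} and a rotation, we may assume \eqref{split} with $F=I$, $S=A$ and $e=e_n$. Put $T=S_+-S_-$, so that $Te_n=0$.

Let $\chi(y)$ equal $1-\mu$ for $|y|<\mu$, equal $-\mu$ for $\mu<|y|<1$, and vanish for $|y|>1$. It is even and has mean zero. So $\chi=\psi_0''$ for some $\psi_0\in W^{2,\infty}(\R)$ supported in $[-1,1]$. For small $\eta>0$ write $z=(z',z_n)$ and put
\[
h=\eta(1-|z'|^2),\qquad \Omega=\{|z_n|<h\},\qquad \psi=h^2\psi_0(z_n/h)\ \text{ in }\Omega,
\]
with $\psi=0$ outside $\Omega$. Then $\psi\in W^{2,\infty}(\R^n)$, and in $\Omega$
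\[
D^2\psi=\chi(z_n/h)\,e_n^{\otimes2}+O(\eta).
\]
Define
\begin{align*}
\Phi&=z+\xi\,\partial_n\psi,\\
\Sigma&=A+T\,\partial_n^2\psi-(T\nabla\partial_n\psi)\otimes e_n-e_n\otimes(T\nabla\partial_n\psi)+(T:D^2\psi)\,e_n^{\otimes2}.
\end{align*}
The matrix $\Sigma$ is symmetric, equals $A$ outside $\Omega$, and satisfies $\dv\Sigma=0$ identically. At almost every point of $\Omega$,
\[
(D\Phi,\Sigma)=(F_\pm,S_\pm)+O(\eta)
\]
for one of the two signs.

The map $\Phi$ preserves each line parallel to $\xi$. Its derivative along such a line is $\det D\Phi$, which is bounded below by a positive constant for small $\eta$. Hence $\Phi$ is a bi-Lipschitz homeomorphism of $\R^n$, equal to the identity outside $\Omega$. Set
\[
\tilde u=E\,\Phi^{-1},\qquad \tilde A\circ\Phi=\frac{D\Phi\,\Sigma\,D\Phi^T}{\det D\Phi}.
\]
For every test function $\zeta$,
\[
\int(\nabla\tilde u\,\tilde A)\nabla\zeta\,dx=\int E\,\Sigma\,\nabla(\zeta\circ\Phi)\,dz=0 .
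\]
So $(\tilde u,\tilde A)$ is a piecewise smooth modification in $\Omega$. Its states $[E,D\Phi,\Sigma]$ lie in $\mathcal O$ for small $\eta$. Now apply (M2).
\end{proof}

The last lemma replaces a bounded anisotropy by a dispersion of isotropic coated ellipsoids. The construction is that of \cite{Ta,Mi}. We give the proof because we need a lower bound on the corrector.

\begin{lemma}\label{ellipsoid}
Let $A$ be symmetric with $I\le A\le\Lambda_0I$, and let $E$ have rank two. In every bounded open set the constant state $(E,A)$ has a modification $(\tilde u,\sigma I)$ with $\sup|\tilde u-u|$ arbitrarily small, $\sigma\approx1$ and $|\nabla\tilde u|\approx|E|$. The constants depend only on $n$ and $\Lambda_0$.
\end{lemma}

\begin{proof}
We may assume $A=\diag(\lambda_j)$. For $c_1,\dots,c_n>0$, define $\rho(x)\ge0$ outside the core $\{\sum x_j^2/c_j<1\}$ by $\sum_jx_j^2/(c_j+\rho)=1$. Put $\Pi(\rho)=\prod_j(c_j+\rho)^{1/2}$ and, for $\beta_0>0$,
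\[
f_j(\rho)=1+\beta_0\int_0^\rho\frac{d\rho'}{(c_j+\rho')\Pi(\rho')}.
\]
With $\Xi=\sum_ix_i^2/(c_i+\rho)^2$ we have
\[
\partial_j\rho=\frac{2x_j}{(c_j+\rho)\Xi},\qquad |\nabla\rho|^2=\frac4\Xi,\qquad \Delta\rho=\frac{4\Pi'}{\Xi\,\Pi}.
\]
It follows that $x_jf_j(\rho)$ is harmonic. Its normal derivative on a level surface of $\rho$, with unit normal $\mathbf n$, equals $(f_j+2\beta_0/\Pi)\mathbf n_j$.

Define $\Psi_j=x_j/f_j(1)$ in the core, $\Psi_j=x_jf_j(\rho)/f_j(1)$ in the shell $\{0\le\rho<1\}$, and $\Psi_j=x_j$ outside. Give the shell a conductivity $\sigma_0<1$, and the core the conductivity $\sigma_0(1+2\beta_0/\Pi(0))$. Then the normal fluxes match at $\rho=0$. They match the exterior fluxes $\lambda_j\mathbf n_j$ at $\rho=1$ exactly when
\begin{equation}\label{match}
\frac{\Pi(1)}{\beta_0}+\mathcal H_j(y)=\frac{2\sigma_0}{\lambda_j-\sigma_0},\qquad j=1,\dots,n,
\end{equation}
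where $y_j=1/c_j$ and
\[
\mathcal H_j(y)=y_j\int_0^1\frac1{1+\rho y_j}\prod_i\Big(\frac{1+y_i}{1+\rho y_i}\Big)^{1/2}d\rho .
\]

The map $\mathcal H$ is smooth near $y=0$, with $\mathcal H(0)=0$ and $D\mathcal H(0)=I$. Also $\mathcal H_j$ has the sign of $y_j$. Fix a small $\sigma_0=\sigma_0(n)$. The inverse function theorem then gives $y_j>0$ with
\[
\mathcal H_j(y)=\frac{2\sigma_0}{\lambda_j-\sigma_0}-\frac{\sigma_0}{\Lambda_0}>0 .
\]
Taking $\beta_0=\Pi(1)\Lambda_0/\sigma_0$ solves \eqref{match}. All parameters depend continuously on $(\lambda_j)\in[1,\Lambda_0]^n$.

On the closed shell,
\[
\det D\Psi=\prod_j\frac{f_j(\rho)}{f_j(1)}\cdot\Big(1+\sum_j\frac{f_j'}{f_j}\,x_j\partial_j\rho\Big)>0,
\]
because $f_j'>0$ and $x_j\partial_j\rho\ge0$. By compactness, $D\Psi$ and its inverse are bounded in terms of $n$ and $\Lambda_0$. Take $\tilde u=E\Psi$ and apply (M2).
\end{proof}

\section{Proof of Main Results}

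\subsection{Proof of the Corrector Theorem}\label{proofcorrector}

The proof has three steps. Note that \eqref{final} bounds the gradient by $Ct$ and the flux by $Ct^{p-1}$.

\smallskip
\noindent\textbf{STEP 1.} Consider a constant state in $\cG(M,t)$. The matrix $M|E|^{2-p}A$ lies between $I$ and $M^2I$. Lemma~\ref{ellipsoid} gives a modification with $\sigma\approx|E|^{p-2}$ and $|\nabla\tilde u|\approx|E|<Mt$. This is \eqref{final}, with $C=C(n,p,M)$.

\smallskip
\noindent\textbf{STEP 2.} We show by induction on $j$ that the theorem holds, with the same $C$, for every constant state in $\cL_j$. Let a state split into two states of the open set $\cL_j$. Lemmas~\ref{lens} and~\ref{affine} give a piecewise constant modification with states in $\cL_j$, with bounded gradient and flux, which changes the function by at most $\delta/2$.

On each of its pieces apply the induction hypothesis, with $\delta/2$ in place of $\delta$. The new gradients and fluxes are uniformly bounded by \eqref{final}. So (M1) applies and gives the required modification.

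\smallskip
\noindent\textbf{STEP 3.} For a general solution $(u,A)$, apply Lemma~\ref{affine} with the open set $\mathcal O=\cL(M,t)$. On each piece the state is constant and lies in some $\cL_j$, so Step 2 applies there. Since $C$ does not depend on $j$, we conclude by (M1). \qed

\subsection{Proof of Theorem~\ref{main}}

Let $n$ and $(u_0,A_0)$ be as in Theorem~\ref{homog}, and put $n(p)=n$. On the annulus $\{2^j<|x|<2^{j+1}\}$, $j\in\mathbb Z$, the states of $(u_0,A_0)$ lie in $\cL(M,2^{-j})$. Apply Theorem~\ref{corrector} on each annulus with $\delta=1/4$. We obtain $u$ and $\sigma$ on $\R^n\setminus\{0\}$ such that $u$ is locally Lipschitz and
\[
|u-u_0|\le\tfrac14,\qquad |\nabla u|\le\frac C{|x|},\qquad C^{-1}|\nabla u|^{p-2}\le\sigma\le C|\nabla u|^{p-2}.
\]
Since $p<n$, we have $u\in W^{1,p}_{loc}(\R^n)\cap L^\infty(\R^n)$.

The difference $\sigma\nabla u-\nabla u_0\,A_0$ is a sum of divergence free fields, one for each annulus. The partial sums are dominated by $C|x|^{1-p}$, which is locally integrable. Hence $\dv(\sigma\nabla u)=0$ in $\R^n$.

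The gradient $\nabla u$ has rank two almost everywhere, so we may put $a=C\sigma|\nabla u|^{2-p}$. Then $1\le a\le C^2$, and $u$ is a weak solution of \eqref{system}. By convexity it is a local minimizer of \eqref{energy}.

The map $u_0$ takes every sphere centered at the origin onto the closed unit disc. Both $u$ and $u_0$ are continuous away from the origin. So the essential oscillation of $u$ on every ball centered at the origin is at least $3/2$.

For $n>n(p)$, extend $u$ and $a$ so that they are independent of the additional variables. \qed

\subsection{Proof of Corollary~\ref{smooth}}

Let $a_j$ be mollifications of $a$, so that $a_j\to a$ almost everywhere. Let $u_j$ minimize $\int_{B_1}a_j|\nabla v|^p$ over $v\in u+W^{1,p}_0(B_1;\R^2)$. Projection onto a disc containing the range of $u$ does not increase the energy. By uniqueness, $|u_j|\le\|u\|_\infty$.

By minimality,
\[
\limsup_{j\to\infty}\int_{B_1}a_j|\nabla u_j|^p\le\int_{B_1}a|\nabla u|^p .
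\]
If $v$ is a weak limit of a subsequence of $u_j$, then $a_j^{1/p}\nabla u_j\rightharpoonup a^{1/p}\nabla v$ along this subsequence. Lower semicontinuity and uniqueness of the minimizer give $v=u$. Thus $u_j\to u$ in $L^p(B_1)$. If the $u_j$ were equicontinuous in $B_{1/2}$, then $u$ would have a continuous representative there, contrary to Theorem~\ref{main}. \qed

\section{Summary}

Bounded minimizers of the $p$-Laplace system with a rough scalar coefficient need not be continuous. Theorem~\ref{main} gives examples with two components for all $p\in(1,2)\cup(4,\infty)$, in dimension three when $p<4/3$ and in a dimension depending on $p$ otherwise. They arise from field fluctuations in layered microstructures, which allow strongly anisotropic homogenized responses at fixed contrast. Theorem~\ref{corrector} turns any piecewise smooth homogenized solution using these responses into an exact solution. The range $2<p\le4$, the smallest dimension for a given $p$, and the smallest admissible contrast $\Lambda$ are left open.

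\end{document}
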